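\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dn}{d^{\nabla}}

\title[Hyperbolic cone-manifolds in all dimensions]{Rigidity and existence of hyperbolic cone-manifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that hyperbolic cone-manifolds with cone angles at most $2\pi$ are locally rigid relative to their cone angles, in every dimension $n\geq 3$ and with no restriction on the singular set. Cusps are allowed when $n\geq 4$. This extends the three-dimensional theorems of Hodgson--Kerckhoff, Mazzeo--Montcouquiol and Weiss.

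We also show that every closed smooth manifold of dimension $n\geq 3$ carries such a structure, obtained from a cusped one by hyperbolic Dehn filling. Finally, when $n\geq 4$ and the singular set is an embedded submanifold with a wide enough tube, the cone angles themselves cannot vary.
\end{abstract}

\maketitle

\section{Introduction}
Two theorems underlie the use of hyperbolic cone-manifolds in dimension three. Thurston's Dehn filling theorem provides cone structures on all closed orientable three-manifolds. The rigidity theorem of Hodgson and Kerckhoff \cite{HK} says that a structure with cone angles at most $2\pi$ can move only if its cone angles do.

Martelli and Riolo \cite{MR} discovered explicit paths of hyperbolic cone four-manifolds that behave like Thurston's Dehn fillings, and asked for a more general understanding of such deformations. We prove here a rigidity theorem and an existence theorem that hold in all dimensions.

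\subsection*{Deformations}
A \emph{hyperbolic cone-manifold} is for us a complete space glued from finitely many hyperbolic $n$-simplices, possibly with ideal vertices. The simplices of codimension two are the \emph{ridges}, and the total angle around a ridge is its \emph{cone angle}. A \emph{deformation} changes the shapes of the simplices and keeps the gluing pattern: see Section \ref{prelim:section}.

This covers the closed cone-manifolds of Thurston \cite{Th}, which can be triangulated \cite{LP}. It also covers every family of complete structures glued from finite-volume polytopes of constant combinatorics, like those of \cite{MR}.

\subsection*{Main result}
\begin{teo}\label{main:teo}
Let $M$ be a hyperbolic cone $n$-manifold with all cone angles $\leq 2\pi$. Suppose that $n\geq 3$, and that $n\geq 4$ if $M$ has cusps.
\begin{enumerate}
\item Every infinitesimal deformation of $M$ that preserves the cone angles is trivial.
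\item Every continuous deformation of $M$ with constant cone angles consists of cone-manifolds isometric to $M$.
\item Up to isometry, only finitely many cone-manifolds have the same combinatorial triangulation and the same cone angles as $M$. Those sufficiently close to $M$ are isometric to $M$.
\end{enumerate}
\end{teo}

In dimension three, local rigidity is due to Hodgson and Kerckhoff \cite{HK} when the singular set is a link. For graphs it is due to Weiss \cite{W1,W2} and to Mazzeo and Montcouquiol \cite{MM}. The bound $2\pi$ cannot be dropped \cite{Iz}. In higher dimension, Montcouquiol \cite{Mo} proved infinitesimal rigidity for closed cone-manifolds whose singular set is a smooth submanifold. For doubles of convex polytopes the question is the infinitesimal Stoker problem, on which see \cite{MM} and the recent polyhedral approach of Winter \cite{Wi}.

Theorem \ref{main:teo} allows singular strata of every codimension. It applies in particular to the cone four-manifolds of Theorems 1.1 and 1.2 in \cite{MR}, which have cusps and are singular along immersed surfaces or foams.

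\subsection*{Hyperbolic Dehn fillings}
The structures of Theorem \ref{main:teo} exist on all closed smooth manifolds.

\begin{teo}\label{exist:teo}
Let $N$ be a closed connected smooth manifold of dimension $n\geq 3$ and let $\varepsilon>0$. There are a smooth triangulation of $N$ and an analytic path $\{M_t\}_{t\in[0,t_1]}$ of hyperbolic cone-manifolds with this triangulation, all with cone angles $<2\pi$, such that:
\begin{itemize}
\item $M_0$ is a complete finite-volume structure on the complement of the vertices;
\item $M_t$ is a structure on the whole of $N$ for every $t>0$;
\item the cone angles of $M_{t_1}$ are greater than $2\pi-\varepsilon$.
\end{itemize}
\end{teo}

The cusp sections of $M_0$ are Euclidean cone-spheres, and each cusp is filled with a point. This is one of the kinds of Dehn filling introduced in \cite{MR}. In contrast with Thurston's theorem, the singular set is a whole skeleton of the triangulation. For manifolds with stably trivial tangent bundle, the existence of a cone structure with angles $\leq 2\pi$ follows from an approximation theorem of Petrunin \cite{Pe}.

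\subsection*{Varying the cone angles}
Martelli and Riolo asked when the cone angles along an immersed geodesic surface in a four-manifold can be varied. Their surfaces have double points. In the embedded case we find an obstruction that has no analogue in dimension three.

\begin{teo}\label{embedded:teo}
Let $M_s$ be a $C^1$ deformation of closed hyperbolic cone $n$-manifolds, with $n\geq 4$ and cone angles $\leq 2\pi$. Suppose that each $M_s$ is singular only along an embedded totally geodesic submanifold $\Sigma$ of codimension two, and that $\Sigma$ has an embedded tube of radius $R$ with
$$\sinh R>\frac 1{\sqrt{n-1}}.$$
Then the cone angles are constant and all the $M_s$ are isometric. The condition on $R$ holds automatically if the cone angles along $\Sigma$ are $\leq\frac\pi 4$.
\end{teo}

We do not prove global rigidity, and we do not determine in general which variations of the cone angles can be realised.

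\subsection*{Sketch of the proof}
The outline of the proof of Theorem \ref{main:teo} is classical. We represent a deformation by a symmetric tensor, subtract the symmetrised derivative of a one-form $X$ to make it traceless and divergence-free, and apply the Bochner formula of Calabi and Koiso \cite[Chapter 12]{Be}. The difficulty is the integration by parts. In \cite{HK,Mo,MM,W2} it is justified by expanding the solutions near the singular set, and this becomes hard when there are many nested strata.

We use no expansion. The integration by parts needs only that $X$, $dX$ and $\delta X$ lie in the Sobolev space $W^{1,2}$. This follows at once if $d+\delta$, acting on ordinary forms of all degrees, is self-adjoint on $W^{1,2}$. We prove that statement by induction on the dimension, and it is the only step in the proof of (1) that uses the bound $2\pi$.

The induction goes back to Cheeger's vanishing theorem for polyhedral spaces \cite{Ch} and to the spectral criterion for cones \cite{BS}. Related arguments appear in \cite{W1,WXY}.

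\subsection*{Structure of the paper}
Section \ref{prelim:section} contains the definitions and some standard formulas. In Section \ref{dirac:section} we study $d+\delta$. Theorems \ref{main:teo}, \ref{embedded:teo} and \ref{exist:teo} are proved in Sections \ref{rigidity:section}, \ref{embedded:section} and \ref{exist:section} respectively.

\section{Preliminaries}\label{prelim:section}

\subsection{Cone-manifolds}
Let $T$ be a finite connected simplicial complex of pure dimension $n$. We require that every $(n-1)$-simplex lie in exactly two $n$-simplices, and that the simplices of higher codimension have connected links. Some vertices may be declared \emph{ideal}, and the others are \emph{finite}.

Assign a number $\lambda_{ab}>0$ to each edge, so that every $n$-simplex is represented by a basis $v_0,\ldots,v_n$ of $\matR^{n,1}$ with
$$\langle v_a,v_b\rangle=-\lambda_{ab},\qquad
\langle v_a,v_a\rangle=\begin{cases}-1&\text{if $a$ is finite,}\\ 0&\text{if $a$ is ideal.}\end{cases}$$
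Such assignments form an open semialgebraic set $\Lambda$. The positive cone on each basis cuts out a simplex of $\matH^n$, and these simplices glue to a cone-manifold $M=M_\lambda$. The cone angles are analytic functions of $\lambda$.

Near an ideal vertex $v$ the \emph{height} $t=-\log(-\langle x,v\rangle)$ is well defined. For large $t_0$ the set $t\geq t_0$ is a \emph{cusp}
$$S\times[t_0,\infty),\qquad dt^2+e^{-2t}g_S,$$
where $S$ is a closed Euclidean cone-manifold. Hence $M$ is complete and has finite volume.

Every point of $M$ has a neighbourhood that is a hyperbolic cone over its \emph{unit tangent space}, a closed spherical cone-manifold. The point is \emph{regular} if this space is the round sphere, and \emph{singular} otherwise. By induction on the dimension, a point is regular exactly when $T$ is a PL manifold near it and the ridges containing it have angle $2\pi$. So the singular set is a subcomplex determined by $T$ and the cone angles.

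We write $M^\circ$ for the complement of all the closed ridges.

\subsection{Infinitesimal deformations}
A \emph{deformation} is a path $\lambda(s)$ in $\Lambda$, and an \emph{infinitesimal deformation} is a tangent vector $\dot\lambda$. We identify the spaces $M_{\lambda(s)}$ by the projective maps that match the bases $v_a$. This gives a family of developing maps $\dev_s\colon\widetilde{M^\circ}\to\matH^n$.

Their derivative in $s$ is a continuous vector field $Y$ on $\widetilde{M^\circ}$. On each simplex $Y$ is \emph{projective}: its value at $x$ is the tangential part of $Ax$, where $A$ is the linear map $v_a\mapsto\dot v_a$.

Following \cite{HK}, a vector field on $\widetilde{M^\circ}$ is \emph{automorphic} if every deck transformation changes it by a Killing field. Two such fields are \emph{equivalent} if their difference descends to $M^\circ$. The field $Y$ is automorphic, and $\dot\lambda$ is \emph{trivial} if $Y$ is equivalent to a Killing field. This means that the holonomy is stationary up to conjugation.

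\subsection{Tensors}
We denote by $H$ the closure of the smooth compactly supported tensor fields on $M^\circ$, of any given type, in the norm $(\|u\|^2+\|\nabla u\|^2)^{1/2}$. Here $\|\cdot\|$ is the $L^2$ norm.

\begin{lemma}\label{cutoff:lemma}
Let $u$ be a smooth tensor field on $M^\circ$ that is bounded on bounded sets. If $u,\nabla u\in L^2$, then $u\in H$.
\end{lemma}
\begin{proof}
After cutting off in the cusps we may suppose that $u$ has bounded support. Let $r$ be the distance from the ridges. Let $\chi_\epsilon$ be $0$ for $r\leq\epsilon^2$, be $1$ for $r\geq\epsilon$, and be affine in $\log r$ in between. The ridges have codimension two, so $\int|\nabla\chi_\epsilon|^2\to 0$ on bounded sets. Therefore $\chi_\epsilon u\to u$.
\end{proof}

We identify vector fields with one-forms and write
$$\delta^*X=\nabla X-\tfrac12 dX$$
for the symmetric part of $\nabla X$. For a symmetric two-tensor $h$ we set $\beta(h)=-\operatorname{div}h+\frac12 d\tr h$. We also view two-tensors as one-forms with values in $T^*M^\circ$, with exterior derivative $\dn$ and formal adjoint $\delta^\nabla$.

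The following formulas are standard \cite[Chapters 1 and 12]{Be}; we state them for curvature $-1$. First,
\begin{equation}\label{bianchi:eqn}
2\beta(\delta^*X)=\nabla^*\nabla X+(n-1)X=(d+\delta)^2X+2(n-1)X.
\end{equation}
A smooth symmetric $h$ is an \emph{infinitesimal Einstein deformation} if it solves the linearisation of $\mathrm{Ric}+(n-1)g=0$, which is
\begin{equation}\label{einstein:eqn}
\nabla^*\nabla h-2h+2(\tr h)g-2\delta^*\beta(h)=0.
\end{equation}
This holds whenever $h$ is locally of the form $\delta^*Y$. Finally, if $h$ is traceless and divergence-free, then
\begin{equation}\label{weitz:eqn}
\delta^\nabla\dn h=\nabla^*\nabla h-nh.
\end{equation}

\section{The operator $d+\delta$}\label{dirac:section}
In this section only, $M$ may also be a closed spherical cone-manifold, and $M^\circ$ may be the complement of any subcomplex of codimension $\geq 2$ containing the singular set. Unit tangent spaces are again of this kind.

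We write $D=d+\delta=\sum_i c(e_i)\nabla_{e_i}$, where $e_i$ is an orthonormal frame and $c(v)=v\wedge{}-\iota_v$. If $\kappa=\pm1$ is the curvature, then $D^2=\nabla^*\nabla+\kappa k(n-k)$ on $k$-forms. Hence $H$ is also the closure of the compactly supported forms in the graph norm of $D$.

\begin{prop}\label{dirac:prop}
Suppose that all cone angles are $\leq2\pi$. If $\psi$ is an $L^2$ form and $D\psi\in L^2$ as a distribution on $M^\circ$, then $\psi\in H$. That is, $D$ is self-adjoint with domain $H$.
\end{prop}
\begin{proof}
We use induction on $n$. The case $n=1$ is classical, so let $m=n-1\geq1$.

\emph{Reduction to a flat cone.}
Since $M$ is complete, Lipschitz cut-offs and a partition of unity reduce the problem to a form supported in a small cone neighbourhood of a point. Let $L$ be its unit tangent space. The metric there is $e^{2f}(dr^2+r^2g_L)$ with $e^{-f}=1+\kappa r^2/4$. After rescaling $k$-forms by $e^{kf}$, the operator $D$ becomes $e^{-f}$ times the operator of the flat cone, plus a bounded term of order zero. We may therefore work on the flat cone over $L$, with $\psi$ supported in $r<1$.

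\emph{The operator on $L$.}
Let $E$ be the restriction to $L^\circ=\{r=1\}$ of the bundle of forms of the cone, with its flat connection. We trivialise along rays by parallel transport and set $\nu=c(\partial_r)$. Then
$$D=\nu\Big(\partial_r+\frac Br\Big),\qquad B=-\sum_{i=1}^m\nu\,c(e_i)\nabla_{e_i},$$
where $B$ is a symmetric operator on sections of $E$. From $\nabla_{e_i}\nu=c(e_i)$ we get $B\nu=\nu(m-B)$. The identity $D^2=\nabla^*\nabla$ on the cone then gives
\begin{equation}\label{link:eqn}
\nabla^*\nabla=B^2-(m-1)B\qquad\text{on }L^\circ.
\end{equation}

Identify the forms on $L^\circ$ with the even part of $E$, by sending $\varphi$ to $\varphi$ if its degree is even and to $-\nu\varphi$ if it is odd. This turns $B$ into $d_L+\delta_L$ plus a bounded term of order zero. The odd part is related to the even part by $\nu$. By induction, $B$ is essentially self-adjoint on $C^\infty_c(L^\circ,E)$. Let $A$ be the closure of $B-\frac m2$.

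\emph{The spectrum of $A$ avoids $(-\frac12,\frac12)$.}
Let $m\geq2$. The inequality $|B\varphi|^2\leq m|\nabla\varphi|^2$ and \eqref{link:eqn} give
$$(m-1)\big(\|B\varphi\|^2-m\langle B\varphi,\varphi\rangle\big)\geq0$$
for compactly supported $\varphi$. Hence $\|A\varphi\|\geq\frac m2\|\varphi\|$.

If $m=1$, then $L$ is a circle of length $\alpha\leq2\pi$. The even part of $E$ is a trivial bundle, on which $B=J\partial_\theta$ for a parallel complex structure $J$. The spectrum of $B$ is therefore $\frac{2\pi}\alpha\matZ$ on the even part and $1-\frac{2\pi}\alpha\matZ$ on the odd part. Both sets avoid $(0,1)$ because $\alpha\leq2\pi$.

\emph{Cutting off the apex.}
The function $u=r^{m/2}\psi$ takes values in $L^2(L^\circ,E)$ and is square-integrable with respect to $dr$. It satisfies
$$u'+\frac Aru=w,\qquad w\in L^2,$$
when tested against $C_c^\infty(L^\circ,E)$, and hence when tested against the domain of $A$. We can thus apply the spectral projections of $A$ to this equation. The projections to $[-j,j]$ converge to the identity in the graph norm, so we may suppose that $u$ takes values in a spectral subspace on which $A$ is bounded.

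Split $u=u_++u_-$ according to the sign of $A$. Then
$$u_+(r)=\int_0^r(s/r)^Aw_+(s)\,ds,\qquad u_-(r)=-\int_r^1(s/r)^Aw_-(s)\,ds.$$
The first formula has no homogeneous term $r^{-A}u_0$, since for $A\geq\frac12$ a non-zero one is not square-integrable. The second uses $u(1)=0$. It follows that
$$\|u(r)\|\leq\int_0^r\|w(s)\|\,ds+r^{1/2}\int_r^1s^{-1/2}\|w(s)\|\,ds.$$
By the Cauchy--Schwarz inequality, $\|u(r)\|^2=o(r|\log r|)$ as $r\to0$. For the logarithmic cut-off $\chi_\epsilon(r)$ of Lemma \ref{cutoff:lemma} we obtain
$$\int|\chi_\epsilon'|^2\|u\|^2\,dr=o(1)\int_{\epsilon^2}^{\epsilon}\frac{|\log r|}{r\log^2\epsilon}\,dr\longrightarrow0.$$
So $\chi_\epsilon u\to u$ in the graph norm.

Finally, $\chi_\epsilon u$ is a graph limit of finite sums $\sum_i f_i(r)\varphi_i$, with $f_i\in C_c^\infty(0,1)$ and $\varphi_i$ in the domain of $A$. By essential self-adjointness we can take $\varphi_i\in C_c^\infty(L^\circ,E)$. Therefore $\psi\in H$.
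\end{proof}

\section{Rigidity}\label{rigidity:section}
In this section $M$ is as in Theorem \ref{main:teo}.

\subsection{The vanishing theorem}
We call a two-tensor $h$ \emph{admissible} if there are smooth two-tensors $h_i$ with compact support in $M^\circ$ such that $h_i\to h$ and $\dn h_i\to\dn h$ in $L^2$. The $h_i$ need not be symmetric. Every two-tensor in $H$ is admissible.

\begin{prop}\label{gauge:prop}
Let $h_0$ be an infinitesimal Einstein deformation of $M^\circ$ with $\beta(h_0)\in L^2$ and $\tr h_0\in H$. There is a smooth one-form $X\in H$ such that $\delta^*X$ is admissible, and $h=h_0-\delta^*X$ is traceless, divergence-free, and satisfies
\begin{equation}\label{main:eqn}
\delta^\nabla\dn h+(n-2)h=0.
\end{equation}
\end{prop}
\begin{proof}
By Proposition \ref{dirac:prop} the equation
$$\big(D^2+2(n-1)\big)X=2\beta(h_0)$$
has a unique solution with $X\in H$ and $DX\in H$. The quadratic form $\|DX\|^2$ on $H$ splits as a sum over the degrees, so $X$ is a one-form. Thus
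$$X\in H,\qquad dX\in H,\qquad\delta X\in H,$$
and $X$ is smooth on $M^\circ$ by ellipticity.

Choose compactly supported $X_i\to X$ in $H$. Then $\nabla X_i\to\nabla X$ in $L^2$. The tensor $\dn\nabla X_i$ is the curvature applied to $X_i$, so it also converges in $L^2$. Hence $\nabla X$ is admissible, and so is $\delta^*X=\nabla X-\frac12dX$.

By \eqref{bianchi:eqn} we have $\beta(h)=0$. The trace of \eqref{einstein:eqn} is then
$$\nabla^*\nabla\tr h+2(n-1)\tr h=0.$$
Since $\tr h=\tr h_0+\delta X$ lies in $H$, we may integrate by parts and get $\tr h=0$. Consequently $\operatorname{div}h=0$, and \eqref{main:eqn} follows from \eqref{einstein:eqn} and \eqref{weitz:eqn}.
\end{proof}

\begin{cor}\label{vanishing:cor}
Every infinitesimal Einstein deformation $h_0\in H$ equals $\delta^*X$ for some smooth one-form $X$ on $M^\circ$.
\end{cor}
\begin{proof}
The tensor $h$ of Proposition \ref{gauge:prop} is now admissible. Pairing \eqref{main:eqn} with the approximations $h_i$ and passing to the limit gives $\|\dn h\|^2+(n-2)\|h\|^2=0$. So $h=0$.
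\end{proof}

\subsection{Smoothing a deformation}
We now show that the deformations preserving the cone angles are represented in $H$.

\begin{lemma}\label{smoothing:lemma}
Suppose that the derivative of every cone angle along $\dot\lambda$ vanishes. Then the field $Y$ of $\dot\lambda$ is equivalent to a smooth field $Y'$ with $\delta^*Y'\in H$.
\end{lemma}
\begin{proof}
Suppose first that $M$ is closed.

\emph{Near a ridge.}
Let $U_F$ be the open star of a ridge $F$. The fundamental group of $U_F\cap M^\circ$ is generated by a meridian. On a lift of this set, normalise the developing maps so that the linear span of $F$ does not move. This subtracts a Killing field $K_F$ from $Y$. The holonomy of the meridian is now a rotation about a fixed axis, with stationary angle. Hence $Y-K_F$ is invariant under the meridian.

Consider the linear map that is $v_a\mapsto\dot v_a$ on the span of $F$ and zero on its orthogonal complement. It commutes with the rotation, so its projective field $P_F$ is invariant too. Therefore
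$$Z_F=Y-K_F-P_F$$
descends to $U_F\cap M^\circ$. It is projective on each simplex and vanishes along $F$. The field $Y-Z_F$ is smooth on the preimage of $U_F\cap M^\circ$.

\emph{Patching.}
Let $\varrho$ be the distance from the skeleton of codimension three. Below, $c$ and $C$ are positive constants depending on $M$ and $\dot\lambda$. Given $x$ with $\varrho(x)>0$, let $F$ be spanned by the vertices carrying the $n-1$ largest barycentric coordinates of $x$. The smallest of these coordinates is comparable to $\varrho(x)$. Thus $U_F$ contains the ball $B(x,c\varrho(x))$, and $\dist(x,F)\leq C\varrho(x)$.

Take a Whitney cover of $\{\varrho>0\}$ by balls of radius comparable to $\varrho$, each of which is either an ordinary hyperbolic ball or is centred on a ridge. Radial bump functions on these balls give a partition of unity $\{\phi_F\}$, smooth on $M^\circ$, with
$$|\nabla\phi_F|\leq C\varrho^{-1},\qquad|\nabla^2\phi_F|\leq C\varrho^{-2}.$$
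On the support of $\phi_F$, the distance from $F$ is at most $C\varrho$ and the distance from $M\setminus U_F$ is at least $c\varrho$. In particular $|Z_F|\leq C\varrho$ there.

The field
$$Y'=Y-\sum_F\phi_FZ_F=\sum_F\phi_F(Y-Z_F)$$
is equivalent to $Y$ by the first expression and smooth by the second. On a fixed lift of each simplex, the first expression gives $|Y'|+|\nabla Y'|\leq C$ and $|\nabla^2Y'|\leq C\varrho^{-1}$. The function $\varrho^{-1}$ is square-integrable, because the codimension is three. So $\delta^*Y'\in H$ by Lemma \ref{cutoff:lemma}.

\emph{The cusps.}
If $M$ has cusps, the same construction works on every bounded set. In a cusp $S\times[t_0,\infty)$ we identify the varying structures differently, by the identity in $t$ and by piecewise affine maps of the sections. This replaces $Y$ with an equivalent field there.

We smooth this field by applying the construction above to the Euclidean cone-manifold $S$, with affine fields in place of projective ones. We get a field $Y''$ with $\delta^*Y''=e^{-2t}k$, where $k$ is a bounded tensor on $S^\circ$ with $\nabla k\in L^2(S^\circ)$. Hence
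$$|\delta^*Y''|\leq C,\qquad|\nabla\delta^*Y''|\leq C\big(1+e^t|\nabla k|_{g_S}\big).$$
The volume element is $e^{-(n-1)t}\,dt\,d\mathrm{vol}_S$, so both are square-integrable when $n\geq4$. We pass from $Y'$ to $Y''$ with a cut-off function of $t$ on $[t_0,t_0+1]$. Both fields satisfy the bounds of the previous step on that region, and Lemma \ref{cutoff:lemma} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:teo}-(1)]
By Lemma \ref{smoothing:lemma} and Corollary \ref{vanishing:cor} we have $\delta^*Y'=\delta^*X$ for a field $X$ on $M^\circ$. Then $Y'-X$ is a Killing field equivalent to $Y$.
\end{proof}

\subsection{From holonomies to isometries}
We use two facts of Alexandrov geometry \cite{AKP}. A complete Euclidean cone-manifold with angles $\leq2\pi$ has non-negative curvature. A complete space of non-negative curvature that contains a line splits isometrically as a product along that line.

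\begin{lemma}\label{split:lemma}
Let $C_p$ be the Euclidean tangent cone of $M$ at a point $p$, and let $V\neq0$ be a parallel vector field on $C_p^\circ$. Then $C_p=\matR\times C'$, with $V$ tangent to the first factor.
\end{lemma}
\begin{proof}
Suppose that $|V|=1$. The trajectories of $V$ that reach a ridge cover a countable union of sets of dimension $\leq n-1$, so some trajectory is defined for all times. The function $\langle V,r\partial_r\rangle$ has gradient $V$. It is thus $1$-Lipschitz and grows with unit speed along this trajectory, which is therefore a line. The resulting splitting gives a parallel field that agrees with $V$ along the line, and hence everywhere.
\end{proof}

\begin{prop}\label{path:prop}
If the cone angles are constant along a $C^1$ path $\lambda(s)$ starting at $M$, then all the $M_s=M_{\lambda(s)}$ are isometric.
\end{prop}
\begin{proof}
We first note that $M_s^\circ$ has no Killing field $K\neq0$. On each simplex $K$ is the restriction of a Killing field of $\matH^n$, so $|K|+|\nabla K|$ is bounded outside the cusps and is $O(e^t)$ inside them. Thus $K\in H$. By \eqref{bianchi:eqn} we have $\nabla^*\nabla K+(n-1)K=0$, and so $K=0$.

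By Theorem \ref{main:teo}-(1), the field $Y_s$ is therefore equivalent to a unique Killing field. This is the unique solution of a linear system whose coefficients are continuous in $s$, so it is continuous in $s$. We integrate it to a path of isometries and use these to renormalise $\dev_s$. The holonomy is now constant, and $Y_s$ descends to $M_s^\circ$.

The singular set $\Sigma$ is the same subcomplex for all $s$. The maps $\dev_s$ extend to local homeomorphisms on the universal cover of $M\setminus\Sigma$. The equation
$$\dev_s(x(s))=y,\qquad y\text{ constant},$$
defines a local flow on $M\setminus\Sigma$, whose maps are local isometries between the structures $M_s$. It suffices to show that this flow is complete. Its maps are then isometries between the regular sets, and extend to their metric completions.

A trajectory cannot escape into a cusp. Indeed, let $y=\sum_i a_iv_i$ lie in a simplex with ideal vertex $v_0$. Since $\langle v_0,\dot v_0\rangle=0$, we have
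$$|\langle y,\dot v_0\rangle|\leq C\sum_{i>0}a_i\leq C'|\langle y,v_0\rangle|,$$
so the height has bounded derivative.

To see that a trajectory cannot reach $\Sigma$, let $r(s)$ be the distance in $M_s$ from $x(s)$ to $\Sigma$. This function is locally Lipschitz. Fix a time $s$ at which it is differentiable, and let $\gamma$ be a shortest unit-speed geodesic in $M_s$ from $x(s)$ to $\Sigma$, ending at $p$.

At nearby times $s'$, the same curve with its initial point adjusted to $x(s')$ gives an upper bound for $r(s')$, with equality at $s'=s$. In the developed picture its initial point is fixed and its final point has velocity $Y_s(p)$. The first variation formula gives
$$r'(s)=\langle Y_s(p),\gamma'\rangle.$$
The values of $Y_s$ at $p$ in the various simplices containing $p$ define a parallel field $V$ on $C_p^\circ$. If $V\neq0$, Lemma \ref{split:lemma} shows that $\Sigma$ contains a geodesic through $p$ in the directions $\pm V$, and $\gamma$ is orthogonal to it. In both cases $r'(s)=0$. Hence $r$ is constant.
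\end{proof}

\begin{proof}[Proof of Theorem \ref{main:teo}-(2) and (3)]
Let $Z\subset\Lambda$ be the set of structures with the same cone angles as $M$. For every ridge $F$ with cone angle $\alpha_F$, the function $e^{i\alpha_F}$ on $\Lambda$ is semialgebraic. The set $Z$ is a union of components of a common level set of these functions, so it is semialgebraic.

Hence $Z$ has finitely many components. Each is open in $Z$ and is connected by piecewise $C^1$ paths. By Proposition \ref{path:prop}, each component consists of isometric cone-manifolds.
\end{proof}

\section{Embedded singular sets}\label{embedded:section}
We now prove Theorem \ref{embedded:teo}, adapting the estimates of boundary terms in \cite{HK,HK2}. Here $\Sigma$ is a fixed subcomplex. In each structure, the metric on a closed tube $U$ of radius $R$ around $\Sigma$ is locally
$$dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,g_\Sigma,\qquad\theta\in\matR/\alpha\matZ.$$
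We fix a time and set $a=\dot\alpha/\alpha$, a number that depends on the component of $\Sigma$. By Proposition \ref{path:prop} it is enough to prove that $a=0$ on every component.

\subsection{The model deformation}
We write $(k_r,k_\theta,k_\Sigma)$ for the diagonal tensor on $U$ with these three eigenvalues, assumed to be functions of $r$. For a constant $a$ and a function $u(r)$, we have
\begin{equation}\label{radial:eqn}
k=\delta^*(a\theta\,\partial_\theta+u\,\partial_r)=(u',\ a+u\coth r,\ u\tanh r).
\end{equation}
If $e_\theta$ and $e$ are unit vectors in the directions of $\theta$ and $\Sigma$, then
\begin{equation}\label{radial2:eqn}
\dn k(\partial_r,e_\theta,e_\theta)=a\coth r+u,\qquad\dn k(\partial_r,e,e)=u.
\end{equation}
The choice $u=-\frac a{n-1}\coth r$ gives the traceless and divergence-free tensor
$$h_a=\frac a{n-1}\Big(\frac1{\sinh^2r},\ n-2-\frac1{\sinh^2r},\ -1\Big).$$
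We define the boundary term
$$b(h,k)=\int_{\partial U}\langle\iota_{\partial_r}\dn h,k\rangle.$$
By \eqref{radial2:eqn},
\begin{equation}\label{boundary:eqn}
b(h_a,h_a)=\frac{n-2}{(n-1)^2}\coth R\,\Big(n-1-\frac1{\sinh^2R}\Big)\int_{\partial U}a^2.
\end{equation}

\begin{lemma}\label{normal:lemma}
The field $Y$ is equivalent to a field whose symmetrised derivative $h$ is smooth on $M\setminus\Sigma$, is traceless, and satisfies \eqref{main:eqn}. Moreover, $k=h-h_a$ agrees on $U$ with an admissible tensor.
\end{lemma}
\begin{proof}
We repeat the proof of Lemma \ref{smoothing:lemma} with one change. If $F\subset\Sigma$, the meridian alters $Y-K_F$ by $\dot\alpha\,\partial_\theta$, so we set
$$Z_F=Y-K_F-P_F-a\theta\,\partial_\theta.$$
On a lift of a simplex, the first derivative of $\theta\,\partial_\theta$ is bounded and the second is $O(r^{-1})$. For $F\subset\Sigma$ the field $Y-Z_F-a\theta\,\partial_\theta$ is projective. For $F\not\subset\Sigma$ we have $r\geq c\varrho$ on the support of $\phi_F$. Hence the bounds obtained earlier for $Y'$ now hold, near $\Sigma$, for $Y'-a\theta\,\partial_\theta$.

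Let $\chi$ be a cut-off function equal to $1$ on $U$ and supported in a slightly larger tube, and set
$$h_0=\delta^*\Big(Y'-\chi\frac a{n-1}\coth r\,\partial_r\Big).$$
Then $h_0-\chi h_a\in H$. It follows that $\tr h_0\in H$ and $\beta(h_0)\in L^2$. Proposition \ref{gauge:prop} provides $h=h_0-\delta^*X$, and $h-\chi h_a$ is admissible.

It remains to check smoothness across the ridges outside $\Sigma$. A set of codimension two is removable for $W^{1,2}$ weak solutions, by the cut-off of Lemma \ref{cutoff:lemma}. So $X$ solves its elliptic equation weakly on $M\setminus\Sigma$ and is locally $W^{2,2}$ there. Then $h$ is locally $W^{1,2}$ and solves $\nabla^*\nabla h=2h$ weakly, and hence is smooth.
\end{proof}

The next lemma is where we need $n\geq4$.

\begin{lemma}\label{cross:lemma}
We have $b(h_a,k)=b(k,h_a)=0$.
\end{lemma}
\begin{proof}
On each component of $U$, average $k$ over the level sets of $r$ to get $\bar k=(k_r,k_\theta,k_\Sigma)$. This is the orthogonal projection to the tensors that are invariant under all local symmetries of the tube. Natural differential operators and their adjoints preserve invariant tensors, and so commute with this projection. The two boundary terms thus depend only on $\bar k$. We show that $\bar k=0$.

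Like $k$, the tensor $\bar k$ preserves the curvature $-1$ to first order. After subtracting some $\delta^*(u\,\partial_r)$, it is a variation of the functions $f$ and $w$ in the metric $dr^2+f^2d\theta^2+w^2g_\Sigma$. Since $\dim\Sigma\geq2$, the curvature equations include
$$w'^2=w^2-1,\qquad f'w'=fw.$$
Linearising the first shows that $\dot w$ is a multiple of $\sinh r$, which we remove by adding a constant to $u$. The second then gives $\dot f=a'\sinh r$ for a constant $a'$. So $\bar k$ has the form \eqref{radial:eqn}, with $a'$ in place of $a$.

The condition $\tr\bar k=0$ reads
$$(u\sinh r\cosh^{n-2}r)'=-a'\sinh r\cosh^{n-2}r.$$
Thus $u=c_0/r+O(r)$ for some constant $c_0$. Since $\bar k\in L^2$ we get $c_0=0$. Since $\dn\bar k\in L^2$, formula \eqref{radial2:eqn} gives $a'=0$. Hence $u=0$.
\end{proof}

Green's formula and \eqref{main:eqn} give
$$\int_{M\setminus U}|\dn h|^2+(n-2)|h|^2=-b(h,h),\qquad\int_U|\dn k|^2+(n-2)|k|^2=b(k,k).$$
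There is no contribution from $\Sigma$ in the second formula, by admissibility. With Lemma \ref{cross:lemma} we obtain
$$b(h_a,h_a)=b(h,h)-b(k,k)\leq0.$$
By \eqref{boundary:eqn} and the hypothesis on $R$, this forces $a=0$. The first assertion of Theorem \ref{embedded:teo} follows.

\subsection{Small cone angles}
Let now $R$ be the supremum of the radii of the embedded tubes around $\Sigma$. Along a geodesic that leaves $\Sigma$, the function $r$ increases until it reaches $R$. So every geodesic arc that meets $\Sigma$ exactly at its endpoints has length at least $2R$. Some such arc, from $p$ to $q$, has length $2R$ and is orthogonal to $\Sigma$.

Suppose that the cone angle $\alpha$ at $p$ is at most $\frac\pi4$. The normal geodesics from $p$ do not return to $\Sigma$ before time $2R$, so they sweep out an immersed hyperbolic sector of radius $2R$ and angle $\alpha$. Its chord is a geodesic arc from $q$ to itself. If $2\ell$ is its length, then
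$$\sinh R\leq\sinh\ell=\sinh2R\,\sin\tfrac\alpha2.$$
Therefore $\cosh R\geq1/(2\sin\frac\pi8)>1.3$, and $\sinh^2R>\frac13\geq\frac1{n-1}$. This proves the last assertion of Theorem \ref{embedded:teo}.

\section{The Dehn fillings}\label{exist:section}
To prove Theorem \ref{exist:teo} we make $N$ nearly flat by rescaling, choose a Delaunay triangulation, and inscribe its simplices in a horosphere. In the flat case this produces the boundary of a convex hull, as in the classical description of Delaunay decompositions (compare \cite{EP}). The perturbation that keeps the triangulation non-degenerate is a standard device, developed for manifolds in \cite{BDG}.

\subsection{The triangulation}
Fix a Riemannian metric $g$ on $N$, and let $N_j=(N,j^2g)$ with $j$ large. Choose a maximal $1$-separated subset of $N_j$, and move its points one at a time by less than $\frac1{10}$, as follows.

Work in normal coordinates at the point to be moved, and consider the points already placed within distance $20$. We place the new point at distance at least $\eta$ from every affine subspace spanned by at most $n$ of them, and from every sphere through $n+1$ affinely independent ones. The number of these subspaces and spheres is bounded in terms of $n$, and each excludes a volume $O(\eta)$. So this is possible for some $\eta>0$ that depends only on $n$. Let $V_j$ be the resulting set.

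Choose any points $p_j\in V_j$. In normal coordinates at $p_j$, a subsequence of the $V_j$ converges on bounded sets to a set $V\subset\matR^n$ that is $\frac45$-separated and $\frac{11}{10}$-dense. We call $V$ a \emph{limit net}. The limit nets form a compact family.

Changes of normal coordinates converge to Euclidean isometries, so $V$ inherits the conditions above. That is, in a subset of $V$ of diameter $\leq10$, any $n+1$ points are affinely independent and no $n+2$ points lie on a sphere. A sphere with no point of $V$ inside has radius $\leq\frac{11}{10}$. Hence the Delaunay decomposition of $V$ is a triangulation, and all the other points lie strictly outside the circumscribed sphere of each $n$-simplex.

We define a complex $T_j$ with vertex set $V_j$. A set of $n+1$ points of diameter $\leq3$ spans a simplex if, in normal coordinates at one of them, their circumscribed sphere has radius $\leq2$ and has no point of $V_j$ inside. Along any subsequence as above, the strict inequalities imply that $T_j$ eventually agrees with the Delaunay triangulation of $V$ on each bounded set, and that its edge lengths converge.

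Map $T_j$ to $N$ by taking Riemannian centres of mass of the vertices of each simplex. Along any such subsequence these maps converge to the identity of $\matR^n$, in $C^1$ on each simplex. A $C^1$-small perturbation of a smooth triangulation of a compact set is a non-degenerate embedding \cite[Section 8]{Mu}. Since the $p_j$ were arbitrary, for large $j$ our map is a local homeomorphism that embeds the part of $T_j$ within distance $20$ of each vertex. Two points with the same image lie in one such part. So the map is a smooth triangulation of $N$.

\subsection{The cone structures}
Let $\ell_{ab}$ be the distance in $N_j$ between the vertices $a$ and $b$. For large $j$, the edge lengths of each simplex of $T_j$ are those of a non-degenerate Euclidean simplex, with vertices $y_0,\ldots,y_n\in\matR^n$.

For $t\geq0$ we replace this simplex by the hyperbolic $n$-simplex with vertices
$$(y_0,t),\ \ldots,\ (y_n,t)$$
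in the upper half-space model of $\matH^{n+1}$. Its vertices are represented by vectors with Gram matrix
$$\langle v_a,v_b\rangle=-t^2-\tfrac12\ell_{ab}^2.$$
These simplices glue to a cone-manifold $M_t$ that depends analytically on $t$. It is a structure on $N$ when $t>0$. When $t=0$ all the vertices are ideal, and $M_0$ is complete and of finite volume by Section \ref{prelim:section}.

\begin{lemma}\label{hull:lemma}
When this construction is applied to the Delaunay triangulation of a limit net $V$, all the cone angles are $<2\pi$ for every $t\geq0$. They tend to $2\pi$ as $t\to\infty$, uniformly in $V$.
\end{lemma}
\begin{proof}
Each lifted $n$-simplex lies in a hyperplane of $\matH^{n+1}$. This is a hemisphere that meets $\matR^n\times\{t\}$ in the circumscribed sphere of the Euclidean simplex. All the other points of $V\times\{t\}$ lie strictly on one side of it.

The simplices around a ridge $F$ are therefore distinct facets of the convex hull of their vertices. They form a cycle, so they are all the facets containing $F$. The face $F$ has codimension three in this polytope, and its link is a convex spherical polygon whose interior angles are $<\pi$. The cone angle at $F$ is the perimeter of this polygon, which is $<2\pi$.

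As $t\to\infty$ the simplices shrink and their dihedral angles tend to the Euclidean ones. The convergence is uniform because the limit nets form a compact family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist:teo}]
Choose $t_1$ so that all the cone angles in Lemma \ref{hull:lemma} exceed $2\pi-\frac\varepsilon2$ at $t=t_1$. By compactness, they are bounded above by a constant less than $2\pi$, for all limit nets and all $t\in[0,t_1]$.

A cone angle is a continuous function of $t$ and of the edge lengths in the star of its ridge. For large $j$, every such star in $T_j$ is as close as we wish to a star in a limit net. The path $M_t$ built from $T_j$ then has all the required properties.
\end{proof}

\begin{rem}
For $t>0$ every ridge of $M_t$ is singular, and the map from edge lengths to cone angles is an immersion at $M_t$. Indeed, for a vector in the kernel of its differential, Theorem \ref{main:teo}-(1) lets us assume that $Y$ descends to $M_t^\circ$. The value of $Y$ at a vertex of a simplex is then fixed by the rotations about all the ridges through that vertex. It is therefore zero, and $\dot\lambda=0$. So every closed smooth manifold of dimension $\geq3$ carries a smooth family of hyperbolic cone structures, with one parameter for each edge, that is locally embedded in the space of cone angles.
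\end{rem}

\end{document}
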